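\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}{Proposition}[section]
\newtheorem{lmm}{Lemma}[section]
\newtheorem{crl}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
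\newcommand{\hch}{\widehat{\ch}}
\newcommand{\hCH}{\widehat{\CH}}
\newcommand{\hdeg}{\widehat{\deg}\,}
\newcommand{\hc}{\widehat{c}}

\title{The Maillot--R\"ossler formula for semi-abelian schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the formula conjectured by Maillot and R\"ossler for the arithmetic Chern character of the cohomology of a semi-abelian scheme with multiplication by an abelian number field. It holds in every degree, as an identity in the arithmetic Chow group with logarithmic singularities, once the conductor is inverted. It was known for abelian schemes. We deduce the arithmetic volumes of the Hilbert modular varieties of abelian totally real fields and of the unitary Shimura varieties of any signature over an imaginary quadratic field, up to logarithms of the inverted primes. The proof uses isogenies that divide the degeneration of a family by an integer. They are compared by a Koszul complex that becomes orthogonally split after rescaling.
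\end{abstract}

\maketitle

\section*{Introduction}

Arithmetic intersection numbers of automorphic vector bundles are expected to be given by logarithmic derivatives of $L$-functions. Many of the moduli spaces concerned are not compact, and the subject of this paper is the contribution of their boundary.

Let $G$ be a generically abelian, polarized semi-abelian scheme over an arithmetic variety $B$, with an action of the integers of a number field $K$. Let $E$ be its Hodge bundle and $H=E\oplus\Lie G'$ its Hodge cohomology in degree one, where $G'$ is the dual of $G$. These bundles split according to the embeddings $\sigma$ of $K$. They carry metrics, which are singular where $G$ degenerates. In \cite[Conjecture 2.1]{MR1}, Maillot and R\"ossler conjectured that for every $l\geq1$ and every Artin character $\chi$ with the parity of $l$,
\begin{equation*}\label{intro}
\sum_\sigma\chi(\sigma)\,\hch_l(\ov H_\sigma)=
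-\Big(2\frac{L'(\chi,1-l)}{L(\chi,1-l)}+\sum_{j=1}^{l-1}\frac1j\Big)
\sum_\sigma\chi(\sigma)\,a\big(\ch_{l-1}(\ov E_\sigma)\big).\tag{*}
\end{equation*}
(We omit a multiple of $\log 2$, which vanishes when $2$ is inverted; compare \cite{MR2}.) The arithmetic Chow groups needed to give a meaning to \eqref{intro} were constructed by Burgos, Kramer and K\"uhn in \cite{BKK}.

Two kinds of results are available. If $G$ is an \emph{abelian} scheme and $K$ is abelian over $\Q$, then \eqref{intro} follows from the arithmetic Lefschetz formula. This is due to K\"ohler \cite{Koehler} for $K=\Q$ and to Maillot and R\"ossler \cite{MR2} in general. The argument uses analytic torsion forms of smooth fibrations, and both papers leave degenerating families open. For such families, certain intersection numbers have been computed by means of explicit modular forms. This was done by Bost and K\"uhn \cite{Kuehn} for modular curves, by Bruinier, Burgos and K\"uhn \cite{BBK} for Hilbert modular surfaces, by H\"ormann \cite{Hoermann} for orthogonal groups, by Jung and von Pippich \cite{JvP} for abelian surfaces, and by Bruinier and Howard \cite{BH} for unitary groups of signature $(n-1,1)$. Over function fields, Feng, Yun and Zhang \cite{FYZ} have obtained volume formulas for general groups.

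We prove \eqref{intro} for \emph{semi-abelian} schemes, for every abelian field $K$, every $\chi$ and every $l$ (Theorem \ref{main}). If $K\subset\Q(\zeta_m)$ with $m\geq3$, the base is any regular, flat and projective scheme over $\Z[\zeta_m,1/N]$, with $N$ a multiple of $m$. Thus the boundary contributes nothing. For instance, if $K$ is totally real and abelian of degree $d$, then on a compactified Hilbert modular variety the bundle $\cL=\det E$ satisfies
$$\hdeg\hc_1(\ov\cL)^{d+1}=-(d+1)\Big(\frac13\frac{\zeta_K'(-1)}{\zeta_K(-1)}+\frac d6\frac{\zeta'(-1)}{\zeta(-1)}+\frac d4\Big)\int c_1(\cL)^d$$
up to logarithms of the primes dividing $N$. We also obtain the corresponding formula in any unitary signature $(r,s)$ over an imaginary quadratic field.

One step of the proof uses a computation from Feliu's construction of Adams operations in higher arithmetic $K$-theory \cite{Feliu}. There, an operation is made to commute strictly with the Chern character by means of a Koszul complex, which becomes orthogonally split when its differential is divided by a square root. Our operations glue $G$ to a constant abelian variety along the $n$-torsion, a construction familiar from the work of Frey and Kani \cite{FK}. This divides the order of contact with the boundary of the moduli space by $n$. A single gluing alters both the metric and the integral structure of $H$. Two coprime gluings, however, form a Koszul complex to which Feliu's computation applies. The result is an operator that preserves both sides of \eqref{intro} and is arbitrarily small on the cohomology supported on the boundary. On a moduli space of large rank, Borel's stability theorem shows that the remaining cohomology is detected by complete subvarieties, where \eqref{intro} is known.

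Section 1 recalls the arithmetic Chow groups and the Koszul computation. Section 2 defines the difference $\delta$ of the two sides of \eqref{intro} and reviews the case of abelian schemes. In Section 3 we show that, for a universal family of large rank, $\delta$ is given by a cohomology class supported on the boundary. Section 4 constructs the gluing operations and proves the theorem. The volumes are computed in Section 5.

\vspace{0.3cm}
\textbf{Notation.} We fix $m\geq3$ and a multiple $N$ of $m$, and put $R=\Z[\zeta_m,1/N]$. An \emph{arithmetic variety} is a regular scheme $B$, flat and projective over $R$. The manifold $B(\C)$ consists of its complex points over all the embeddings of $R$. We write $\cH_j=1+\frac12+\dots+\frac1j$. For a Dirichlet character with $\chi(-1)=(-1)^l$ we put
$$\rho_l(\chi)=\frac{L'(\chi,1-l)}{L(\chi,1-l)}+\frac12\cH_{l-1},$$
where the $L$-function is the primitive one.

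\section{Arithmetic Chern characters}

This section lists the properties of arithmetic Chow groups that will be used, and gives the version of Feliu's computation that we need.

\subsection{Arithmetic Chow groups}
Let $B$ be an arithmetic variety and $D\subset B_\Q$ a divisor with normal crossings. We denote by $\hCH^*(B)$ the arithmetic Chow ring of \cite[\S3]{BKK}, defined by forms with log-log growth along $D$. It receives the ring of Gillet and Soul\'e \cite{GS1}. As in \cite{MR2}, cycles have coefficients in $\ov\Q\subset\C$ and forms have complex coefficients. In other words, we tensor with $\ov\Q$ and impose $t\,a(\eta)=a(t\eta)$, where $a$ is the usual map from forms to $\hCH^*(B)$. Let $z(x)$ and $\omega(x)$ be the cycle class and the curvature of an element $x$. Let $H^{p,p}(B)$ be the subspace of $H^{p,p}(B(\C))$ on which $F_\infty^*=(-1)^p$. The following facts are in \cite[\S\S3--5]{BKK}.

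\begin{enumerate}
\item[(A1)] The rings are contravariant for morphisms $\pi:(B',D')\to(B,D)$ with $\pi^{-1}(D)\subset D'$. We have $x\cdot a(\eta)=a(\omega(x)\wedge\eta)$.
\item[(A2)] The elements of $\hCH^l(B)$ with $z(x)=0$ and $\omega(x)=0$ are the $a(\eta)$ with $\eta\in H^{l-1,l-1}(B)$. The kernel of $a$ on this space is the $\ov\Q$-span of the image of the Beilinson regulator.
\item[(A3)] A hermitian vector bundle $\ov F$ that is log-singular along $D$ has a Chern character $\hch(\ov F)$, compatible with pull-backs, duals and tensor products. Its curvature $\ch(\ov F)$ represents the cohomology class $\ch(F)$. It is additive on short exact sequences up to a Bott-Chern class. This class vanishes if the sequence splits holomorphically and orthogonally over $B(\C)$.
\end{enumerate}

If $p$ divides $N$, then $a(\log p)=0$. The arithmetic degree takes values in
$$\C_N=\C\Big/\sum_{p\mid N}\ov\Q\log p,$$
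and $\hdeg a(\eta)=\frac12\int_{B(\C)}\eta$.

By de Jong's theorem \cite[Theorem 8.2]{dJ}, every integral scheme that is flat and projective over $R$ has an alteration by an arithmetic variety. One can arrange that the inverse image of a given proper closed subset of the generic fiber lies in a divisor with normal crossings. Our alterations will always be of this kind.

\begin{lmm}\label{push}
Let $\pi:B'\to B$ be a morphism of integral arithmetic varieties and let $\eta'\in H^{l-1,l-1}(B')$.
\begin{enumerate}[(i)]
\item If $a(\eta')=0$, then $a(\pi_*\eta')=0$.
\item Let $\pi$ be an alteration and let $x\in\hCH^l(B)$ satisfy $\omega(x)=0$ and $\pi^*x=a(\eta')$. Then $x=a(\pi_*\eta')/\deg\pi$.
\end{enumerate}
\end{lmm}
\begin{proof}
In (i), $\eta'$ is represented, modulo the images of $\partial$ and $\bar\partial$, by a current $\sum t_i\log|f_i|^2\delta_{V_i}$. Here $t_i\in\ov\Q$, and the $f_i$ are rational functions on integral subschemes $V_i$ with $\sum t_i\operatorname{div}f_i=0$. The direct image has the same form: $f_i$ is replaced by its norm if $V_i\to\pi(V_i)$ is generically finite, and is omitted otherwise.

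In (ii), the projection formula gives $z(x)=0$. Hence $x=a(\eta)$ by (A2), and we apply (i) to $\pi^*\eta-\eta'$.
\end{proof}

\subsection{The Koszul complex and Bott-Chern forms}
Multiplying a metric $h$ by a constant $c>0$ amounts to tensoring with a hermitian line, so
\begin{equation}\label{scale}
\hch(F,c\,h)=\hch(F,h)-a\big(\log c\cdot\ch(F,h)\big).
\end{equation}
The next lemma is the argument of \cite[\S4.2]{Feliu}, for a complex with three terms.

\begin{lmm}[cf. \cite{Feliu}]\label{koszul}
Let $0\to\ov F^0\to\ov F^1\to\ov F^2\to0$ be an exact complex of log-singular hermitian bundles on $B$, with differential $d$. Assume that the adjoint $d^*$ is holomorphic on $B(\C)$ and that $dd^*+d^*d=c$ is a positive constant. Then
$$\sum_j(-1)^j\hch(\ov F^j)=-a\Big(\log c\cdot\sum_j(-1)^jj\ch(\ov F^j)\Big).$$
\end{lmm}
\begin{proof}
The complex with differential $d/\sqrt c$ is split, holomorphically and orthogonally, by $d^*/\sqrt c$. Equivalently, we may keep $d$ and multiply the metric of $F^j$ by $c^{-j}$. The formula follows from (A3) and \eqref{scale}.
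\end{proof}

\section{The Maillot--R\"ossler class}

We define the class whose vanishing is predicted by \eqref{intro} and reduce its study to principal polarizations and cyclotomic fields. We then recall why it vanishes for abelian schemes.

\subsection{Semi-abelian families}
Let $K\subset\Q(\zeta_m)$. We identify $\Gal(K/\Q)$ with $\Hom(\cO_K,R)$, and its characters with Dirichlet characters. Until Section 5 we fix $l\geq1$ and a character $\chi$ of $\Gal(K/\Q)$ with $\chi(-1)=(-1)^l$.

Let $G\to B$ be a semi-abelian scheme with an action of $\cO_K$, which is abelian over an open set $U$ containing $B_\Q\setminus D$. Suppose that the dual of $G_U$ extends to a semi-abelian scheme $G'$ over $B$. Let $\phi$ be a polarization of $G_U$ whose Rosati involution induces complex conjugation on $K$. Put
$$E=(\Lie G)^\vee,\qquad H=H(G)=E\oplus\Lie G'.$$
At a complex point of $U$ with fiber $A$, the fiber of $H$ is $H^{1,0}(A)\oplus H^{0,1}(A)$. We declare the summands orthogonal and put $\|\alpha\|^2=\frac1{2\pi}|\langle\alpha,\bar\alpha\rangle|$ on each of them, where the pairing is dual to the Riemann form of $\phi$. For the elliptic curve $\C/(\Z+\Z\tau)$ this gives $\|2\pi i\,dz\|^2=4\pi\operatorname{Im}\tau$.

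The action of $\cO_K$ gives orthogonal decompositions $\ov E=\bigoplus\ov E_\sigma$ and $\ov H=\bigoplus\ov H_\sigma$, indexed by $\Gal(K/\Q)$. Homomorphisms between the generic fibers of semi-abelian schemes extend over a normal base \cite[I.2.7]{FC}. We use this without further mention.

\begin{dfn}
These data form a \emph{$K$-family} if the metric is log-singular along $D$, so that the terms of \eqref{intro} are defined. Its \emph{Maillot--R\"ossler class} is
$$\delta(G)=\sum_\sigma\chi(\sigma)\Big(\hch_l(\ov H_\sigma)+a\big(2\rho_l(\chi)\ch_{l-1}(\ov E_\sigma)\big)\Big)\in\hCH^l(B).$$
The family is \emph{cyclotomic} if $K=\Q(\zeta_m)$ and $\phi$ is principal. In that case $\gamma$ denotes the action of $\zeta_m$, and we index the summands by $u\in(\Z/m)^\times$.
\end{dfn}

The condition on the metric holds on toroidal compactifications of moduli spaces \cite[\S6]{BKK}, and is preserved by pull-back. The class $\delta$ commutes with pull-back and is additive for products of families.

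By Griffiths' formula, the curvatures of the two Hodge summands of $\ov H_\sigma$ are, up to a common sign, $\vartheta^*\wedge\vartheta$ and $\vartheta\wedge\vartheta^*$, where $\vartheta$ is the Kodaira--Spencer map. Their positive powers have opposite traces. Therefore
\begin{equation}\label{flat}
\ch(\ov H_\sigma)=\rk H_\sigma,\qquad\omega(\delta(G))=0.
\end{equation}
The rank of $H_\sigma$ does not depend on $\sigma$.

\begin{lmm}\label{zarhin}
For every $K$-family $G$ there is a cyclotomic family $G_2$ over $B$ with $\delta(G_2)=8[\Q(\zeta_m):K]\,\delta(G)$.
\end{lmm}
\begin{proof}
Let $G_1=G\otimes_{\cO_K}\Z[\zeta_m]$, with the polarization $\phi_1$ given by $\phi$ and the form $\operatorname{Tr}_{\Q(\zeta_m)/K}(x\bar y)$. The algebra $\Z[\zeta_m]\otimes_{\cO_K,\sigma}R$ is a product of copies of $R$, and its primitive idempotents are orthonormal. Hence $\ov H_u(G_1)\cong\ov H_{u|K}(G)$, and likewise for $E$. So $\delta(G_1)=[\Q(\zeta_m):K]\,\delta(G)$.

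Let $\Z[\zeta_m]$ act on $G_1'$ so that $\phi_1$ is linear, and put $G_2=(G_1\times G_1')^4$. Zarhin's trick \cite{Zarhin} gives a principal polarization of $G_2$. Its pull-back to $G_1^8$ by $(1\times\phi_1)^4$ is $\phi_1$ tensored with a positive quadratic form in eight variables. We have
$$H_u(G_2)=H_u(G_1)^4\oplus\big(H_{-u}(G_1)^\vee\big)^4.$$
Over $B(\C)$, the isogeny identifies this bundle with $H_u(G_1)\otimes\C^8$. Both the metric of $G_2$ and the direct sum metric are tensor products of the metric of $H_u(G_1)$ with constant forms on $\C^8$, which do not depend on $u$. Diagonalize these forms simultaneously. As in \eqref{scale}, the Bott-Chern class of the two metrics is a constant multiple of $\ch(\ov H_u(G_1))$. By \eqref{flat} it only affects $\hch_1$, by a term independent of $u$. For $l=1$ the character $\chi$ is odd, so this term disappears from $\delta$. Since $\chi(-1)=(-1)^l$, we obtain $\delta(G_2)=8\delta(G_1)$.
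\end{proof}

\subsection{Abelian schemes}
Let $G$ be a cyclotomic family and $\xi\in\C$ a primitive $m$-th root of unity. For a $\Z/m$-graded bundle $F$ put $\ch_\xi(F)=\sum\xi^u\ch(F_u)$. Let $\Li_s(w)$ be the continuation of $\sum_{k\geq1}w^kk^{-s}$. The Adams operations satisfy $\log\lambda_{-t}=-\sum\psi^kt^k/k$, and $\psi^k$ multiplies $\ch_l$ by $k^l$. Hence the component of degree $l$ of the formal logarithm of $\ch_\xi(\lambda_{-1}H)$ is
\begin{equation}\label{log}
-\sum_u\Li_{1-l}(\xi^u)\ch_l(H_u).
\end{equation}
For smooth metrics the same holds with $\hch$ in place of $\ch$, by \cite[\S7]{GS2}.

Let $\mathfrak f$ be the conductor of $\chi$ and $\tau(\bar\chi)$ the Gauss sum of the primitive character. The relations $\sum_{v^p=w}\Li_s(v)=p^{1-s}\Li_s(w)$ give
\begin{gather}\label{fourier}
\sum_{t\in(\Z/m)^\times}\bar\chi(t)\Li_s(e^{2\pi itu/m})=\chi(u)Z(s),\\
Z(s)=\tau(\bar\chi)\,(m/\mathfrak f)^{1-s}L(\chi,s)\prod_{p\mid m,\ p\nmid\mathfrak f}\big(1-\bar\chi(p)p^{s-1}\big).\nonumber
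\end{gather}
In particular $Z(1-l)\neq0$, and $Z'/Z$ and $L'/L$ have the same value in $\C_N$ at $s=1-l$.

\begin{thm}[K\"ohler \cite{Koehler}, Maillot--R\"ossler \cite{MR2}]\label{abelian}
If a cyclotomic family $G$ is an abelian scheme over $B$, then $\delta(G)=0$.
\end{thm}
\begin{proof}
We repeat the deduction from the Lefschetz formula, to show that only $m$ has to be inverted. The automorphism $\gamma$ defines an action of $\mu_m$. Its fixed scheme is finite \'etale over $B$, of some degree $\nu$, and its conormal bundle is the pull-back of $E$. Apply the arithmetic Lefschetz formula (\cite{Tang} and \cite{GRS}; see \cite[\S6]{MR2}) to $\cO_G$. The direct images are the exterior powers of $\Lie G'$. The equivariant torsion form vanishes because the fixed points in the fibers are isolated \cite[\S2]{Koehler}. The formula therefore reads
$$\hch_\xi(\lambda_{-1}\ov H)=\nu\,\big(1-a(R_\xi(E^\vee))\big).$$
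Here $R_\xi$ is Bismut's equivariant $R$-class. Its component of type $(l-1,l-1)$ is
$$\sum_u\Big(\partial_s+\frac12\cH_{l-1}\Big)\Li_s(\xi^u)\Big|_{s=1-l}
\big((-1)^{l-1}\ch_{l-1}(E_{-u})-\ch_{l-1}(E_u)\big).$$
Take logarithms by \eqref{log}, put $\xi=e^{2\pi it/m}$, multiply by $\bar\chi(t)$ and sum over $t$. By \eqref{fourier} and the parity of $\chi$ we obtain \eqref{intro} with $Z'/Z$ in place of $L'/L$. The difference vanishes by (A1), since $a(\log p)=0$ for $p\mid m$.
\end{proof}

\section{The universal family}

In this section we study $\delta$ on the compactified moduli space of cyclotomic families. We first prove that its cycle class vanishes, so that it is given by a cohomology class. We then show that, in large rank, this class can be taken to be supported on the boundary.

\subsection{Toroidal compactifications}
Let $\cA$ be the moduli scheme over $R$ of principally polarized abelian varieties of dimension $h$ with level $N$ structure. Let $f:\cY\to\cA$ be the universal abelian scheme. The group $\mathcal G=\mathrm{Sp}_{2h}(\Z/N)$ acts on both. A component of $\cY(\C)$ has fundamental group $\Pi=\Lambda\rtimes\Gamma(N)$, with $\Lambda=\Z^{2h}$. We regard $\Pi$ as a group of affine transformations of $\Lambda_\R$.

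We use toroidal compactifications $f:\ov\cY\to\ov\cA$, for which we refer to \cite[IV.6.7, V.2.5, V.5.8, VI.1.1]{FC}, \cite[Theorem 2.15]{Lan2} and, for the analytic description, \cite{Pink}. The cone decompositions are chosen smooth, projective and invariant under the full modular group. We also take them to refine barycentric subdivisions, so that the stabilizer of a cone fixes it pointwise. They have the following properties.

\begin{enumerate}
\item[(T1)] Both schemes are smooth and projective over $R$, and their boundaries are relative divisors with simple normal crossings. The action of $\mathcal G$ extends. An element that fixes a geometric point preserves every boundary component through it. The scheme $\cY$ extends to a semi-abelian scheme over $\ov\cA$, with Hodge bundle $E$.
\item[(T2)] We have $R^if_*\cO=\bigwedge^iE^\vee$, and there is an exact sequence
$$0\to f^*\Omega^1_{\ov\cA}(\log)\to\Omega^1_{\ov\cY}(\log)\to f^*E\to0.$$
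These extend the usual identifications over $\cA$.
\item[(T3)] A power of $\cL=\det E$ is the pull-back of an ample bundle on the minimal compactification $\cA^*$. The map $\ov\cA\to\cA^*$ is an isomorphism over $\cA$.
\item[(T4)] At a point of $\ov\cY(\C)$ lying on $k$ boundary components, the local fundamental group $P\cong\Z^k$ of the complement of the boundary embeds in $\Pi$. It is the group of all elements of $\Pi$ in the span of a cone, inside a commutative unipotent subgroup. In particular, a unipotent element of $\Pi$ with a positive power in $P$ belongs to $P$.
\item[(T5)] Let a disc map to $\ov\cA(\C)$, with the punctured disc mapping to $\cA(\C)$, and let $1+M$ be the monodromy. The form $b(x,y)=\langle x,My\rangle$ is definite on $\Lambda/\ker M$. The multiplicity of the reduced boundary along the disc depends only on the isometry class of $(\Lambda/\ker M,b)$, and is homogeneous of degree one in $b$.
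\end{enumerate}
Indeed, the multiplicity in (T5) is the value at $b$ of the $\mathrm{GL}_h(\Z)$-invariant function that is linear on each cone and equals $1$ on the generators of the rays.

\begin{lmm}\label{trans}
Let $V$ be smooth over $R$, with a relative simple normal crossings boundary. Let $\gamma$ be an automorphism of order dividing $m$ that preserves the boundary, and each of its components through a fixed point. Then $V^\gamma$ is smooth over $R$. A component $W$ of $V^\gamma$ that is not contained in the boundary is transverse to all the boundary strata. Its conormal bundle is the non-invariant part of $\Omega^1_V(\log)|_W$.
\end{lmm}
\begin{proof}
Since $m$ is invertible, $W$ is smooth, and the invariant and non-invariant parts of $\Omega^1_V|_W$ are its cotangent and conormal bundles. Let $D_i$ be a boundary component meeting $W$. The character of $\gamma$ on $\cO(-D_i)|_W$ is constant, and it is trivial outside $D_i$. So the conormal lines of the $D_i$ at a point of $W$ lie in the invariant part, which is the transversality. These lines span the kernel of $\Omega^1_V\to\Omega^1_V(\log)$ on the fiber. The cokernel is detected by residues and is also invariant. The last assertion follows.
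\end{proof}

\textbf{Cyclotomic moduli spaces.}
Fix ranks $(r_u)_{u\in(\Z/m)^\times}$ with sum $h$. Let $g\in\mathcal G$ have order dividing $m$. As $N\geq3$, the scheme $\cA^g$ classifies the objects that have a (unique) automorphism $\gamma$ inducing $g$ on the level structure. The conditions that $\gamma$ be a root of the $m$-th cyclotomic polynomial and that $\rk E_u=r_u$ are open and closed. Let $X$ be the disjoint union over $g$ of the loci so defined. Let $\ov X$ be the disjoint union of their closures, which are unions of components of the $\ov\cA^{g}$.

By Lemma \ref{trans}, $\ov X$ is smooth and projective over $R$, and the boundary of $\ov\cA$ restricts to a relative divisor $D_X$ with simple normal crossings. It carries a cyclotomic family $G_X$. A component of $X(\C)$ is a quotient $\Gamma_X\backslash\mathcal D$. Here $\Gamma_X$ is the centralizer of $\gamma$ in $\Gamma(N)$, and $\mathcal D$ is the product of the symmetric domains of the groups $\mathrm U(r_u,r_{-u})$, over the pairs $\pm u$.

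Let $\ov Y=\ov\cY\times_{\ov\cA}\ov X$, with open part $Y$. Local equations of $\ov X$ have independent differentials in $\Omega^1_{\ov\cA}(\log)$, hence in $\Omega^1_{\ov\cY}(\log)$ by (T2). Therefore $\ov Y$ is smooth and transverse to the boundary, and the base change is Tor-independent. It follows that (T2) holds for $f:\ov Y\to\ov X$. The action of $g$ extends $\gamma$ to an automorphism of $\ov Y$ over $\ov X$.

\subsection{The algebraic Chern character}
For $K=\Q$ and over $\C$, the vanishing of $z(\delta)$ is a theorem of Esnault and Viehweg \cite{EV}; see also \cite{MR3}. We follow their use of an automorphism of finite order on a compactified family.

\begin{lmm}\label{fixed}
No component of $\ov Y^\gamma$ is contained in the boundary.
\end{lmm}
\begin{proof}
The components are smooth over $R$, so we may work over $\C$. Let $y$ be a fixed point. Choose a polydisc $U$ centered at $y$ in which $\gamma$ is diagonal and the boundary is $z_1\cdots z_k=0$. Say that $\gamma$ multiplies $z_j$ by $e^{2\pi i\theta_j}$. We must show that $\theta=(\theta_1,\dots,\theta_k)$ lies in $\Z^k$.

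The relevant component of $Y(\C)$ is the quotient of $\Lambda_\R\times\mathcal D$ by $\Lambda\rtimes\Gamma_X\subset\Pi$. By (T4), a component of the inverse image of $U\cap Y$ is its universal cover, with group $P=\Z^k$. Lift $\gamma$ to this cover so that it translates $\frac1{2\pi i}\log z_j$ by $\theta_j$ for $j\leq k$. The lift is given by an element of the coset $(\Lambda\rtimes\Gamma_X)\gamma$, that is, by an affine map
$$\tilde\gamma(v)=\kappa\gamma v+v_0,\qquad\kappa\in\Gamma_X,\ v_0\in\Lambda.$$
We have $\tilde\gamma^m=m\theta\in P$. Hence $\kappa^m$ is unipotent, and so is $\kappa$, since $\Gamma(N)$ is neat.

Now $\kappa-1$ is divisible by $N$, and $1-\gamma$ divides $N$ in $\Z[\gamma]$. So $\epsilon=\gamma(1-\gamma)^{-1}(\kappa-1)$ is a nilpotent endomorphism of $\Lambda$, and $1-\kappa\gamma=(1-\gamma)(1-\epsilon)$. It follows that $\tilde\gamma$ has a fixed point $x\in N^{-1}\Lambda$. The unipotent map $\tilde\kappa(v)=x+\kappa(v-x)$ then belongs to $\Pi$, and $\tilde\kappa^m=\tilde\gamma^m$. By (T4), $\tilde\kappa\in P$. Thus $m\theta\in m\Z^k$.
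\end{proof}

\begin{prp}\label{algebraic}
We have $z(\delta(G_X))=0$ in $\CH^l(\ov X)_{\ov\Q}$.
\end{prp}
\begin{proof}
Work over a connected component of $\ov X$. The scheme $Y^\gamma$ is a union of $N$-torsion sections, say $\nu$ of them. By Lemma \ref{fixed}, the components $W$ of $\ov Y^\gamma$ are their closures. Each $W\to\ov X$ is a projective birational morphism of regular schemes, so $Rf_*\cO_W=\cO_{\ov X}$ by \cite{CR}. By Lemma \ref{trans} and (T2), the conormal bundle of $W$ is $f^*E$.

Thomason's fixed point formula \cite[Th\'eor\`eme 3.5]{Thomason} says that, in localized equivariant $K$-theory, $Rf_*\cO_{\ov Y}$ is the sum over $W$ of the classes $Rf_*(\lambda_{-1}(f^*E)^{-1})$. With (T2) this becomes $\lambda_{-1}(E^\vee)=\nu\,\lambda_{-1}(E)^{-1}$. Since $H=E\oplus E^\vee$, we get $\ch_\xi(\lambda_{-1}H)=\nu$ for every primitive $m$-th root of unity $\xi$. By \eqref{log} and \eqref{fourier}, $Z(1-l)\sum_u\chi(u)\ch_l(H_u)=0$.
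\end{proof}

\subsection{Complete subvarieties}
Put $d=l-1$ and
$$H_\partial=\ker\big(H^{2d}(\ov X(\C),\Q)\to H^{2d}(X(\C),\Q)\big).$$
Let $\cT^*$ be the graded $\Q$-algebra with generators $c_i(E_u)$, $1\leq i\leq r_u$, and relations $c(E_u)c(E_{-u}^\vee)=1$. It maps to $H^{2*}(\ov X(\C),\Q)$ by \eqref{flat}. It is also the cohomology ring of the compact dual of $\mathcal D$. This dual is a product of Grassmannians, on which $c_1(\cL)$ is an ample class.

Borel's theorem \cite[7.5 and \S9]{Borel} concerns an arithmetic subgroup of an almost simple $\Q$-group. It states that the invariant forms on the symmetric space give the real cohomology, in a range of degrees that tends to infinity with the $\Q$-rank. The group $\Gamma_X$ is arithmetic in the special unitary group of a hermitian space over $\Q(\zeta_m)$. By the Hasse--Minkowski theorem, the Witt index of this space is at least $\min r_u-1$. We can therefore fix $r_0\geq2d+2$ such that, if all $r_u\geq r_0$, then
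\begin{equation}\label{borel}
\cT^d\to H^{2d}(\Gamma_X\backslash\mathcal D,\Q)\quad\text{is onto for every component of }X(\C).
\end{equation}

Let $\ov X_0$ be a connected component of $\ov X$, with open part $X_0$. Put $S=\Spec H^0(\ov X_0,\cO)$. It is finite \'etale over $R$, and $S(\C)$ is the set of components of $\ov X_0(\C)$. A cycle on $\ov X_{0,\Q}$ is called \emph{complete} if the closure of its support in $\ov X_0$ lies in $X_0$. Degrees of zero-cycles are taken over the function field of $S$.

\begin{lmm}\label{complete}
Assume that all $r_u\geq r_0$. Every linear form on $\cT^d$ is of the form $Q\mapsto\deg(Q\cap W)$, for a complete $d$-cycle $W$ with rational coefficients.
\end{lmm}
\begin{proof}
Let $t=\dim X_{0,\Q}$. Let $X_0^*$ and $\partial$ be the images of $\ov X_0$ and of its boundary in $\cA^*$. Every component of $\partial$ dominates $\Spec R$, because $D_X$ is flat over $R$. Over $\C$, the set $\partial$ is the image of the Baily--Borel boundary of $X_0$, which has codimension at least $\sum_{\pm u}(r_u+r_{-u}-1)\geq2d+2$. Hence the scheme $\partial$ has dimension at most $t-2d-1$.

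By (T3) and graded prime avoidance, we can choose successively $t-2d$ sections of powers of $\cL$, each of which lowers the dimension of the preceding intersections with $X_0^*$ and with $\partial$. Their common zero scheme $V\subset\ov X_0$ lies in $X_0$ and has codimension $t-2d$. Its class is a positive multiple of $c_1(\cL)^{t-2d}$.

For $Q'\in\cT^d$, the class $Q'\cap[V_\Q]$ is represented by a cycle on $V_\Q$, and such a cycle is complete. So it suffices to show that the pairing $\deg(QQ'c_1(\cL)^{t-2d})$ is non-degenerate on $\cT^d$. The degree is non-zero on the line $\cT^t$, by (T3). The assertion is then the hard Lefschetz theorem for the compact dual.
\end{proof}

\begin{prp}\label{boundary}
If all $r_u\geq r_0$, then $\delta(G_X)=a(\eta)$ for some $\eta\in H^{d,d}(\ov X)$ lying in $H_\partial\otimes\C$.
\end{prp}
\begin{proof}
We work on $\ov X_0$. By \eqref{flat}, Proposition \ref{algebraic} and (A2), $\delta(G_X)=a(\eta_0)$ for a cohomology class $\eta_0$. Let $(Q_i)$ be a basis of $\cT^d$. By \eqref{borel} we can write
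$$\eta_0=\sum_i\xi_iQ_i+\eta,$$
where the $\xi_i$ are functions on $S(\C)$ and $\eta\in H_\partial\otimes\C$. Lemma \ref{complete} gives complete cycles $W_j$ forming the dual basis. Since $\eta$ vanishes on $X(\C)$, the function $\xi_j$ is the integral of $\eta_0$ along the fibers of $W_j(\C)\to S(\C)$.

Let $w:W\to X_0$ be an alteration of the closure of a component of $W_j$. Then $w^*G_X$ is an abelian scheme, so $a(w^*\eta_0)=0$ by Theorem \ref{abelian}. Apply Lemma \ref{push}(i) to $W\to S$ and sum over the components. We obtain $a(\xi_j)=0$ in $\hCH^1(S)$. By (A1), $a(\xi_jQ_j)=0$ on $\ov X_0$.
\end{proof}

\section{Gluing operations}

It remains to remove the class $\eta$ of Proposition \ref{boundary}. This takes three steps:
\begin{enumerate}[(1)]
\item we attach to a family $G$ a sequence of isogenous families $G_n$;
\item we recover $\delta(G)$ from the $\delta(G_n)$ by a Koszul complex;
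\item we show that, for large $n$, the classifying map of $G_n$ is small on $H_\partial$.
\end{enumerate}

\subsection{Construction}\label{construction}
Let $G$ be a non-zero cyclotomic family over an integral arithmetic variety $B$. In proving that $\delta(G)=0$, we may replace $G$ by a power. By Lemma \ref{push}(ii), we may also replace $B$ by an alteration.

Take an elliptic curve with good reduction everywhere over some number field. The construction of Lemma \ref{zarhin} turns it into a cyclotomic abelian scheme $C_1$ with $\rk E_u=8$ for every $u$. After the replacements just mentioned, we may assume the following.
\begin{itemize}
\item A power $C$ of $C_1$ is defined over $B$, has the same dimension as $G$, and satisfies $\rk E_u(C)\geq r_0$ for all $u$.
\item With $r_u=\rk E_u(G\times C)$, there is a morphism $g:B\to\ov X$ such that $g^*G_X=G\times C$.
\end{itemize}
For the second point, adjoin a level structure to the function field of $B$, and take an alteration of the closure of the graph of the classifying map. Theorem \ref{abelian} gives $\delta(G\times C)=\delta(G)$.

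Let $A$ be the geometric generic fiber of $G$. For a prime $p\nmid m$, the Tate modules $T_pA$ and $T_pC$ are self-dual skew-hermitian lattices of equal rank over the unramified algebra $\Z[\zeta_m]\otimes\Z_p$. Such lattices are classified by their rank \cite{Jacobowitz}. So there is a $\Z[\zeta_m]$-linear isomorphism $T_pA\to T_pC$ that changes the sign of the Weil pairing. We fix one for every $p\nmid m$.

For $n$ prime to $m$, let $\Gamma_n\subset A[n]\times C[n]$ be the graph of the resulting isomorphism, and put
$$A_n=(A\times C)/\Gamma_n.$$
The group $\Gamma_n$ is maximal isotropic. Hence $n$ times the product polarization descends to a principal polarization of $A_n$, and $\gamma$ acts on $A_n$ preserving it.

Let $p\neq q$ be primes not dividing $m$. The varieties $A_p$, $A_q$ and $A_{pq}$, the isogenies between them and level $N$ structures are all defined over a finite extension of the function field of $B$. As before, we obtain an alteration and morphisms
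$$\pi:B'\to B,\qquad g_n:B'\to\ov X\quad(n=p,q,pq),$$
such that $G_n=g_n^*G_X$ has geometric generic fiber $A_n$. We also put $g_1=g\pi$ and $G_1=g_1^*G_X$. Isogenies induce isomorphisms of Hodge bundles in characteristic zero, so
\begin{equation}\label{hodge}
g_n^*\cL\cong\pi^*g^*\cL\quad\text{on }B'_\Q.
\end{equation}

\subsection{The Koszul relation}

\begin{prp}\label{relation}
In $\hCH^l(B')$ we have
$$\pi^*\delta(G)=\delta(G_p)+\delta(G_q)-\delta(G_{pq}).$$
\end{prp}
\begin{proof}
Since $\Gamma_{pq}=\Gamma_p\oplus\Gamma_q$, there is a commutative square formed by the isogenies $G_1\to G_p\to G_{pq}$ and $G_1\to G_q\to G_{pq}$. For each $u$ it gives a complex
\begin{equation}\label{square}
0\to\ov H_u(G_{pq})\to\ov H_u(G_p)\oplus\ov H_u(G_q)\to\ov H_u(G_1)\to0.
\end{equation}
Two opposite sides of the square are factors of multiplication by $p$, and the other two are factors of multiplication by $q$. At every point of $B'$ one of these primes is invertible, so two opposite sides induce isomorphisms on $H_u$. Hence \eqref{square} is exact over all of $B'$.

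An isogeny that pulls back one polarization to $n$ times another induces $\sqrt n$ times an isometry on $H$. Over $B'(\C)$, the complex \eqref{square} is therefore isometric to the tensor product of $\ov H_u(G_1)$ with the Koszul complex
$$0\to\C\xrightarrow{(\sqrt q,\ \sqrt p)}\C^2\xrightarrow{(\sqrt p,\ -\sqrt q)}\C\to0.$$
Here $dd^*+d^*d=p+q$. The secondary Euler characteristic $\sum(-1)^jj\ch(\ov F^j)$ equals $(-2+2)\ch(\ov H_u(G_1))=0$. By Lemma \ref{koszul}, the alternating sum of the arithmetic Chern characters in \eqref{square} is zero. Finally, the forms $\ch_{l-1}(\ov E_u)$ are the same for the four families.
\end{proof}

\subsection{The action on the boundary}

\begin{lmm}\label{divide}
On $B'(\C)$ we have the equality of divisors
$$g_n^*D_X=\frac1n\,\pi^*g^*D_X\qquad(n=p,q,pq).$$
\end{lmm}
\begin{proof}
We compare multiplicities along a small disc, transverse to a divisor of $B'(\C)$ at a general point. Let $\Lambda_A$, $\Lambda_C$ and $\Lambda_n$ be the first homology lattices of the fibers of $\pi^*G$, $C$ and $G_n$ at a point of the punctured disc. Then
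$$\Lambda_A\oplus\Lambda_C=\Lambda_1\subset\Lambda_n\subset\tfrac1n\Lambda_A\oplus\tfrac1n\Lambda_C,$$
and the Riemann form of $\Lambda_n$ is $n$ times that of $\Lambda_1$. The monodromy is $1+M$ with $M=(M_A,0)$, because $C$ is constant.

As $\Gamma_n$ is a graph, $\Lambda_n$ projects \emph{onto} $\frac1n\Lambda_A$. Hence
$$\Lambda_n/\ker M=\tfrac1n(\Lambda_A/\ker M_A).$$
The form of (T5) on this lattice is
$$b_n(x/n,y/n)=n\langle x/n,M_Ay/n\rangle=\tfrac1nb_1(x,y).$$
So $(\Lambda_n/\ker M,b_n)$ is isometric to $(\Lambda_1/\ker M,\frac1nb_1)$, and (T5) gives the result.
\end{proof}

\begin{dfn}
The \emph{gluing operation} attached to $p$ and $q$ is the $\Q$-linear map
$$\Psi_{p,q}=\frac1{\deg\pi}\,\pi_*(g_p^*+g_q^*-g_{pq}^*):\ H_\partial\to H^{2d}(B(\C),\Q).$$
\end{dfn}

The alteration depends on $p$ and $q$, but the source and the target of $\Psi_{p,q}$ do not.

\begin{prp}\label{small}
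The maps $\Psi_{p,q}$ tend to zero, in the real topology, as $\min(p,q)\to\infty$.
\end{prp}
\begin{proof}
We work over $\C$ and put $e=\dim B(\C)$. We may assume that $e\geq d\geq1$. By \cite[8.2.8]{Deligne}, $H_\partial\otimes\C$ is spanned by Gysin images $\iota_*[\alpha]$, where $\iota:D_i\to\ov X$ is a component of the boundary and $\alpha$ is a smooth closed form on $D_i$. Fix such an $\alpha$, and a smooth closed form $\beta$ of degree $2e-2d$ on $B$. It suffices to bound
$$I_n=\int_{B'}g_n^*\iota_*[\alpha]\cup\pi^*[\beta]=\int_{g_n^*D_i}g_n^*\alpha\wedge\pi^*\beta$$
by $c\deg\pi/n$, with $c$ independent of $p$, $q$ and $n$.

Fix ample divisors $L_X$ on $\ov X$ and $L_B$ on $B$, and K\"ahler forms in their classes. Let $\Omega$ be the sum of these forms on $D_i\times B$. By compactness, there is a constant $c_0$ such that $|\alpha\wedge\beta|\leq c_0\Omega^{e-1}$ on every complex $(e-1)$-plane tangent to $D_i\times B$. Put $L_n=g_n^*L_X+\pi^*L_B$, which is nef. Then Lemma \ref{divide} gives
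$$|I_n|\leq c_0\,(g_n^*D_X\cdot L_n^{e-1})=\frac{c_0}n\,(\pi^*g^*D_X\cdot L_n^{e-1}).$$

By (T3), there is a $k$ such that $\cL^k(-L_X)$ has no base point in $X$. Choose an ample divisor $L$ on $B$ such that $L-g^*D_X$ and $L-L_B-k\,g^*c_1(\cL)$ are very ample. By \eqref{hodge}, $\pi^*L-L_n$ is linearly equivalent to an effective divisor. Since $L_n$ and $\pi^*L$ are nef, we can replace the factors one at a time and obtain
$$(\pi^*g^*D_X\cdot L_n^{e-1})\leq(\pi^*L\cdot L_n^{e-1})\leq(\pi^*L)^e=\deg\pi\cdot(L^e).$$
This is the required bound, with $c=c_0(L^e)$.
\end{proof}

\subsection{The formula for semi-abelian schemes}

\begin{thm}[Maillot--R\"ossler formula]\label{main}
Let $m\geq3$, let $N$ be a multiple of $m$ and let $K\subset\Q(\zeta_m)$. Let $G$ be a $K$-family over a regular scheme $B$ that is flat and projective over $\Z[\zeta_m,1/N]$. For every $l\geq1$ and every character $\chi$ of $\Gal(K/\Q)$ with $\chi(-1)=(-1)^l$, the equality
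$$\sum_\sigma\chi(\sigma)\,\hch_l(\ov H_\sigma)=
-a\Big(2\rho_l(\chi)\sum_\sigma\chi(\sigma)\ch_{l-1}(\ov E_\sigma)\Big)$$
holds in $\hCH^l(B)$.
\end{thm}
\begin{proof}
By Lemma \ref{zarhin} we may assume that $G$ is cyclotomic, and then that we are in the situation of \S\ref{construction}. Let $\eta$ be as in Proposition \ref{boundary}. Proposition \ref{relation} gives $\pi^*\delta(G)=a((g_p^*+g_q^*-g_{pq}^*)\eta)$. By Lemma \ref{push}(ii),
\begin{equation}\label{invariant}
\delta(G)=a(\Psi_{p,q}\,\eta)\qquad\text{for all }p,q.
\end{equation}

We cannot pass to the limit here, because the kernel of $a$ is not closed. However, the $\Psi_{p,q}$ are points of the finite-dimensional $\Q$-vector space $\Hom(H_\partial,H^{2d}(B(\C),\Q))$. Their real affine span is closed, so it contains $0$ by Proposition \ref{small}. A system of linear equations over $\Q$ that has a real solution has a rational one. Hence there are finitely many pairs $(p_i,q_i)$ and numbers $t_i\in\Q$ with
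$$\sum t_i=1,\qquad\sum t_i\Psi_{p_i,q_i}=0.$$
By \eqref{invariant}, $\delta(G)=\sum t_i\,a(\Psi_{p_i,q_i}\eta)=0$.
\end{proof}

\section{Arithmetic volumes}

In this section $G$ is a $K$-family whose polarization has degree invertible in $R$. This includes the universal families over the smooth projective toroidal compactifications of \cite{Lan1}, when the level and the degree of the polarization are inverted. All the integrals are taken over $B(\C)$.

The polarization gives an isometry $\ov H_\sigma\cong\ov E_\sigma\oplus\ov E_{\bar\sigma}^\vee$. Hence the left side of \eqref{intro} vanishes for the characters with $\chi(-1)\neq(-1)^l$. By Fourier inversion, Theorem \ref{main} becomes
\begin{gather}\label{single}
\hch_l(\ov E_\sigma\oplus\ov E_{\bar\sigma}^\vee)=-a\Big(2\sum_\tau C_l(\tau\sigma^{-1})\ch_{l-1}(\ov E_\tau)\Big),\\
C_l(w)=\frac1{[K:\Q]}\sum_{\chi(-1)=(-1)^l}\chi(w)\rho_l(\chi).\nonumber
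\end{gather}
Together with (A1), this computes every polynomial in the classes $\hc_i(\ov E_\sigma)$ that lies in the ideal generated by the left sides. The square of this ideal is zero. We work out two cases, with $\cL=\det E$.

\subsection{Hilbert modular varieties}

\begin{crl}[Hilbert modular varieties]
Let $K$ be totally real and abelian of degree $d$. Assume that $G$ has relative dimension $d$ and that $\dim B_\Q=d$. Then, in $\C_N$,
$$\hdeg\hc_1(\ov\cL)^{d+1}=-(d+1)\Big(\frac13\frac{\zeta_K'(-1)}{\zeta_K(-1)}+\frac d6\frac{\zeta'(-1)}{\zeta(-1)}+\frac d4\Big)\int c_1(\cL)^d.$$
\end{crl}
\begin{proof}
The $E_\sigma$ are line bundles. Put $x_\sigma=\hc_1(\ov E_\sigma)$ and $v=\int\prod c_1(E_\sigma)$. For $l=2$ the left side of \eqref{single} is $x_\sigma^2$. So $\int c_1(\cL)^d=d!\,v$, and every monomial divisible by some $x_\sigma^2x_\tau^2$ vanishes, including the case $\sigma=\tau$. The other monomials of degree $d+1$ have the degrees
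$$\hdeg x_\sigma^2\prod_{\tau\neq\sigma}x_\tau=-C_2(1)\,v,\qquad
\hdeg x_\sigma^3\prod_{\tau\neq\sigma,\sigma'}x_\tau=-C_2(\sigma'\sigma^{-1})\,v\quad(\sigma'\neq\sigma).$$
Therefore
$$\hdeg\hc_1(\ov\cL)^{d+1}=-(d+1)!\,v\,d\,\Big(\frac12C_2(1)+\frac16\sum_{w\neq1}C_2(w)\Big).$$
It remains to observe that $d\,C_2(1)=\zeta_K'(-1)/\zeta_K(-1)+d/2$ and that $\sum_wC_2(w)=\zeta'(-1)/\zeta(-1)+1/2$.
\end{proof}

This is the value predicted in \cite{MR1}. For $d=1$ and $d=2$ it agrees in $\C_N$ with \cite{Kuehn} and \cite{BBK}.

\subsection{Unitary Shimura varieties}
Let $K$ be imaginary quadratic, with character $\varepsilon$. Let $E_\sigma$ and $E_{\bar\sigma}$ have ranks $r,s\geq1$, and put $n=r+s$ and $e=rs$. For a partition $\mu$, let $\tr_\mu(j)$ be the value at a $j$-cycle of the irreducible character of $\mathfrak S_{|\mu|}$ attached to $\mu$. Thus $\tr_\mu(1)$ is its degree. For $2\leq l\leq n$ put
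$$w_l=\frac1{\tr_{(s^r)}(1)}\sum_{b=0}^{\min(l,r)-1}(-1)^b\tr_{(s^r)+(l-b,1^b)}(l-1),$$
where partitions are added row by row. Such character sums also occur in the volumes of moduli spaces of shtukas; see \cite{FYZ,Feng}.

\begin{crl}[Unitary Shimura varieties]
If $\dim B_\Q=rs$, then, in $\C_N$,
$$\hdeg\hc_1(\ov\cL)^{rs+1}=-\Big(\frac{(rs+1)(r-s)^2}{2(r+s)}\rho_1(\varepsilon)+2\sum_{l=2}^{r+s}w_l\,\rho_l(\varepsilon^l)\Big)\int c_1(\cL)^{rs}.$$
\end{crl}
\begin{proof}
Let $x_1,\dots,x_r$ and $x_{r+1},\dots,x_n$ be formal Chern roots of $E_\sigma$ and $E_{\bar\sigma}^\vee$. Put $p_l=\sum_{i\leq n}x_i^l$ and $y_l=\sum_{i\leq r}x_i^l$. A hat denotes the corresponding arithmetic class. By \eqref{single} and \eqref{flat},
$$\widehat p_1=-a\big((r-s)\rho_1(\varepsilon)\big),\qquad
\widehat p_l=-a\big(2l\rho_l(\varepsilon^l)\,y_{l-1}\big)\quad(l\geq2).$$
The quotient of $\Q[x]^{\mathfrak S_r\times\mathfrak S_s}$ by $p_1,\dots,p_n$ is the cohomology ring of a Grassmannian of dimension $e$. Hence $y_1^{e+1}=\sum_{l=1}^nP_l\,p_l$ with $P_l$ homogeneous.

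Consider the Gysin map
$$I(P)=\sum_{w\in\mathfrak S_n/(\mathfrak S_r\times\mathfrak S_s)}w\Big(P\prod_{i\leq r<j}(x_i-x_j)^{-1}\Big).$$
It is linear over the symmetric polynomials and lowers degrees by $e$. It sends the Schur polynomial $s_\mu(x_1,\dots,x_r)$ to $s_{\mu-(s^r)}(x_1,\dots,x_n)$ if $\mu$ contains $(s^r)$, and to zero otherwise. In degree $e$ we have $\int P=v\,I(P)$ for a constant $v$. With $F=\tr_{(s^r)}(1)$ this gives $\int c_1(\cL)^e=2^eFv$.

Work modulo products of symmetric polynomials of positive degree. Then $I(y_1^{e+1}y_{l-1})$ is congruent to $I(P_ly_{l-1})\,p_l$. A Schur polynomial of degree $l\leq n$ is congruent to $(-1)^bp_l/l$ if its partition is the hook $(l-b,1^b)$, and to zero otherwise. The Frobenius character formula therefore gives $l\,I(P_ly_{l-1})=Fw_l$ for $l\geq2$. In the same way, by the hook length formula,
$$I(P_1)=\tr_{(s^r)+(1)}(1)=(e+1)F\,r/n.$$
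It follows that
$$\hdeg\widehat y_1^{\,e+1}=-Fv\Big(\frac{(e+1)r(r-s)}{2n}\rho_1(\varepsilon)+\sum_{l=2}^nw_l\,\rho_l(\varepsilon^l)\Big).$$
Finally $\hc_1(\ov\cL)=2\widehat y_1-\widehat p_1$, so
$$\hdeg\hc_1(\ov\cL)^{e+1}=2^{e+1}\,\hdeg\widehat y_1^{\,e+1}+\frac{(e+1)(r-s)}2\rho_1(\varepsilon)\int c_1(\cL)^e.$$
The stated formula follows.
\end{proof}

For $r=1$, the signature treated in \cite{BH}, all the $w_l$ equal $1$. For $r=s=2$ one finds $(w_2,w_3,w_4)=(2,1,2)$.

\begin{rem}
Theorem \ref{main} does not determine the terms at the primes dividing $N$, which \cite{BH} computes in signature $(n-1,1)$. Nor does it cover non-abelian fields $K$. The automorphism $\gamma$ of finite order is essential in Theorem \ref{abelian} and in Proposition \ref{algebraic}, and an extension of the argument to such fields would need a substitute for both.
\end{rem}

\end{document}
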